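\documentclass[11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sperc}{\sigma_{\mathrm{perc}}}

\title{The conductivity exponent\\for high-dimensional random walks\\amongst random walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
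\maketitle

\begin{abstract}
\noindent
We consider random walks amongst i.i.d.\ conductances on $\Z^d$, $d\ge 11$, when the proportion of conducting edges is $p_c+\eps$ and these edges may have arbitrarily heavy-tailed resistances. We estimate the effective conductivity, and hence the diffusion constant of the walk, as $\eps\to0$. For unit conductances we prove that the conductivity is of order $\eps^3$, as predicted by de Gennes. When the resistances have a tail of index $\alpha\in(0,1)$, the walls that cause aging in dimension one change the exponent to $2+1/\alpha$, as predicted by Kogut and Straley. We also identify the power-law prefactor in the low-temperature conductivity of the random barrier model, and show that the critical probability of a slab of thickness $k$ exceeds $p_c$ by an amount of order $k^{-2}$.
\end{abstract}

\section{Introduction}

In this paper, we ask how much a random walk in high dimensions is slowed down by very small conductances. In dimension one, their effect is well understood. If the resistances are i.i.d.\ with a tail of index $\alpha\in(0,1)$, then the largest of them act as walls. Kawazu and Kesten \cite{KK84} found the resulting sub-diffusive scaling limit. Croydon, Kious and Scali \cite{CKS23} proved that the maximum of the walk ages, because it rests against one wall for a time comparable to the age of the system. Both results are governed by a single sequence $d_{n,0}$, the order of the largest of $n$ resistances.

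As is noted in \cite{CKS23}, a walker in dimension two or more can go round a wall. Indeed, for any i.i.d.\ conductances of finite mean whose positive edges are supercritical, the scaling limit is a non-degenerate Brownian motion \cite{ABDH13}. Any lasting effect of the walls must therefore be sought in the diffusion constant, and it should be strongest when detours are long. This happens when the proportion of conducting edges is $p_c+\eps$, with $\eps$ small. One then meets a classical problem, which is difficult even without walls: find the exponent $t$ for which the effective conductivity behaves like $\eps^t$.

Let us describe the predictions. In the picture of Skal and Shklovskii \cite{SS75} and de Gennes \cite{dG76}, the current flows through a network of essentially one-dimensional chains. Above six dimensions, a chain should have about $1/\eps$ edges and span a distance $\eps^{-1/2}$, which leads to $t=3$. Kogut and Straley \cite{KS79} argued that heavy-tailed resistances change the exponent, whose mean-field value becomes $2+1/\alpha$; see also \cite{Str82,MGM86}. This is the mechanism by which Halperin, Feng and Sen \cite{HFS85} explained the non-universal transport exponents of continuum percolation. A related prediction concerns conductances $e^{-\beta U}$, with $U$ uniform on $[0,1]$ and $\beta$ large. The critical path analysis of Ambegaokar, Halperin and Langer \cite{AHL71} gives the leading order $e^{-\beta p_c}$ of the conductivity. Its refinement by Le Doussal \cite{LeD89} and by Ty\v{c} and Halperin \cite{TH89} gives a power-law prefactor, whose mean-field value is $\beta^{-2}$.

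Rigorous work on random walks and percolation exponents has mostly concerned $p=p_c$. We mention the proof of the Alexander--Orbach conjecture in high dimensions by Kozma and Nachmias \cite{KN09}, and the recent scaling limits in the plane \cite{DMMY26} and in high dimensions \cite{SL26}. Less is known just above $p_c$, where the lace expansion does not converge; see \cite{HH17}. Chayes and Chayes \cite{CC86} bounded the conductivity by a multiple of the squared density of the infinite cluster, which gives $t\ge2$ in high dimensions. The conductivity is positive for $p>p_c$ as a consequence of the theorem of Grimmett and Marstrand \cite{GM90}, but the quantitative form of that theorem in \cite{DKT21} only bounds the relevant length by $\exp(C\eps^{-2})$. We are not aware of an earlier proof of the value of $t$ on $\Z^d$ for any $d\ge2$.

Here we prove these predictions for $d\ge11$, the first two up to constants and the third up to logarithms. In particular, walls do matter in high dimensions. Under the wall hypothesis of \cite{CKS23}, the conductivity is of order $\eps^2/d_{1/\eps,0}$, where $d_{n,0}$ is the same sequence as in dimension one.

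\subsection{Model}

Throughout, $d\ge11$, and $p_c$ is the critical probability of nearest-neighbour bond percolation on $\Z^d$. Under $\bP$, the edges carry i.i.d.\ conductances $c_e\in[0,\infty)$, whose law $\mu$ has finite mean. We write $c(x)=\sum_{e\ni x}c_e$, and $\mathcal{C}_\infty$ for the infinite cluster of edges of positive conductance. The \textbf{effective conductivity} is
\begin{equation}\label{eq:sigma}
\sigma(\mu):=\inf_\psi\ \bE\bigg[\sum_{k=1}^d c_{\{0,e_k\}}\big(f_\psi(e_k)-f_\psi(0)\big)^2\bigg],\qquad f_\psi(x):=x_1+\psi(\theta_xc),
\end{equation}
where $\psi$ ranges over bounded measurable functions of the environment and $\theta_x$ is the shift by $x$. When $\mu$ is the Bernoulli law with parameter $p$, we write $\sperc(p)$.

Let $X$ be the constant speed random walk, which jumps from $x$ to $y$ at rate $c_{\{x,y\}}/c(x)$. Suppose that $\bP(c_e>0)>p_c$. By \cite[Theorem 1.1]{ABDH13}, for almost every environment with $0\in\mathcal{C}_\infty$, the diffusively rescaled walk converges to a Brownian motion. By \cite{DFGW89}, its covariance matrix is $D(\mu)$ times the identity, where the \textbf{diffusion constant} is
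\begin{equation}\label{eq:D}
D(\mu)=\frac{2\sigma(\mu)}{\bE[c(0);\,0\in\mathcal{C}_\infty]}.
\end{equation}

We mainly work in the following setting.

\begin{assumption}\label{ass}
Each edge is open with probability $p=p_c+\eps$, where $0<\eps\le p_c/2$. Closed edges have conductance $0$. Open edges have independent resistances $r=1/c_e$ with law $\nu$ on $(0,\infty)$, where $\int r^{-1}\nu(dr)<\infty$. We denote the law of $c_e$ by $\mu_{p,\nu}$.
\end{assumption}

For $n>1$, define the scaling term $\varrho(n)$ as the unique solution of
\begin{equation}\label{eq:rho}
\int \min\{1,r/\varrho(n)\}\,\nu(dr)=\frac1n.
\end{equation}
It is the natural scale for the resistance of $n$ open edges in series. If $\nu$ has finite mean, then $\varrho(n)$ is of order $n$. If $\nu(t,\infty)$ is regularly varying with index $-\alpha$, where $\alpha\in(0,1)$, then by Karamata's theorem $\varrho(n)$ is of the order of
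\[
d_{n,0}:=\inf\{t>0:\ \nu(t,\infty)\le 1/n\}.
\]

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ depending only on $d$, and $a\asymp b$ if $a\lesssim b\lesssim a$. A subscript $\nu$ allows the constant to depend also on $\nu$.

\subsection{Main results}

Our first result states that $t=3$ in the absence of walls.

\begin{theorem}\label{thm:perc}
For all $p\in(p_c,1]$, we have $\sperc(p)\asymp(p-p_c)^3$.
\end{theorem}

The second allows an arbitrary law for the resistances. The constants in it do not depend on that law.

\begin{theorem}\label{thm:walls}
Under Assumption~\ref{ass},
\[
\frac{\eps^2}{\varrho(2p/\eps)}\ \lesssim\ \sigma(\mu_{p,\nu})\ \lesssim\ \frac{\eps^2}{\varrho(p/(2\eps))}.
\]
\end{theorem}

For the random walk, this has the following consequence.

\begin{corollary}\label{cor:walk}
Under Assumption~\ref{ass}, $D(\mu_{p,\nu})\asymp_\nu\sigma(\mu_{p,\nu})/\eps$. Moreover:
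\begin{enumerate}
\item if $\nu$ has finite mean, then $D(\mu_{p,\nu})\asymp_\nu\eps^2$;
\item if $\nu(t,\infty)\sim a/t$ with $a>0$, then $D(\mu_{p,\nu})\asymp_\nu\eps^2/\log(1/\eps)$;
\item if $\nu(t,\infty)$ is regularly varying with index $-\alpha$, $\alpha\in(0,1)$, then
\[
D(\mu_{p,\nu})\asymp_\nu\frac{\eps}{d_{1/\eps,0}}=\eps^{1+1/\alpha+o(1)},\qquad \sigma(\mu_{p,\nu})=\eps^{2+1/\alpha+o(1)}.
\]
\end{enumerate}
\end{corollary}

The third case can be read as saying that a step of length $\eps^{-1/2}$ takes a time $\eps^{-2}d_{1/\eps,0}$. Like the aging time scale $nd_{n,0}$ of \cite{CKS23}, this is the volume behind a wall multiplied by the resistance of the wall.

Our next result concerns the random barrier model, in which no edge is removed and the walls alone bring the system close to criticality.

\begin{theorem}\label{thm:barrier}
Let $\mu_\beta$ be the law of $e^{-\beta U}$, where $U$ is uniform on $[0,1]$. For all sufficiently large $\beta$,
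\[
\beta^{-2}e^{-\beta p_c}\ \lesssim\ \sigma(\mu_\beta)\ \lesssim\ (\log\beta)^3\,\beta^{-2}e^{-\beta p_c}.
\]
\end{theorem}

Finally, the construction behind the lower bounds gives the sharp rate in the theorem of Grimmett and Marstrand.

\begin{theorem}\label{thm:slab}
For $k\ge1$, the slab $S_k=\Z^2\times\{0,\dots,k\}^{d-2}$ satisfies $p_c(S_k)-p_c\asymp k^{-2}$.
\end{theorem}

\begin{remark}
The same results are expected for every $d>6$. The critical estimates that we quote are available on the nearest-neighbour lattice for $d\ge11$, and Lemma~\ref{lem:hit} below also uses $d\ge10$ directly. We do not expect the logarithm in Theorem~\ref{thm:barrier} to be necessary. Our results concern the long-time diffusive regime, and we prove no aging statement for the times before it sets in.
\end{remark}

\subsection{Outline of the proof}

Section~\ref{sec:refined} lists the known estimates that we need, all of which concern $p\le p_c$. It also restates our results as one lower bound and one upper bound.

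The lower bound is proved by sprinkling and renormalisation at a scale $L$, which is a large multiple of $\eps^{-1/2}$. The difficulty is that the critical clusters which we wish to join depend on each other. In Section~\ref{sec:coupling} we therefore sample them in independent copies of the lattice, and only afterwards embed them in a single configuration. We first sample about $L^{d-6}$ clusters of volume $L^4$ per box, which we call hubs. From sprinkled edges on their boundaries we grow further clusters, called probes, which may arrive at other hubs through a second sprinkled edge. The density can be tuned so that a typical hub has many such links, while few links are damaged by the embedding. This is shown in Section~\ref{sec:links}. As in an Erd\H{o}s--R\'enyi graph, any two large sets of hubs in neighbouring boxes are then joined by many disjoint paths of length at most of order $L^2$. In Section~\ref{sec:lower} we deduce that the median of a function over the hubs cannot change from box to box without a cost in energy. This avoids any need to prove local uniqueness of large clusters.

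The upper bound is proved in Section~\ref{sec:upper}. We declare each edge at random to be either a short circuit or a wall, the latter with probability proportional to its resistance, in such a way that the short circuits are slightly subcritical. We build a test function which is constant on their clusters and on dangling ends, and average it over the random choices. The removal of dangling ends goes back to \cite{CC86}, and the averaging gains the missing power of $\eps$. The main results are deduced in Section~\ref{sec:main}.

\section{Critical estimates and refined statements of main results}\label{sec:refined}

\subsection{Known estimates}

Let $|x|$ be the supremum norm, $\la x\ra=\max\{1,|x|\}$, and $B(x,s)=\{y:|y-x|\le s\}$. In Bernoulli percolation $\bP_p$, let $\K(x)$ be the cluster of $x$, and set $\tau_p(x,y)=\bP_p(x\leftrightarrow y)$ and $\tau=\tau_{p_c}$. The following hold for $d\ge11$.

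\begin{enumerate}
\item[(K1)] $\tau(x,y)\asymp\la x-y\ra^{2-d}$ \cite{Har08,FH17}.
\item[(K2)] For distinct $x,y\in B(0,s)$, the $\bP_{p_c}$-probability that $x\leftrightarrow y$ inside $B(0,2s)$ is $\gtrsim\la x-y\ra^{2-d}$ \cite{CH20}.
\item[(K3)] $\bP_{p_c}(|\K(0)|\ge s)\asymp s^{-1/2}$ for $s\ge1$ \cite{BA91,HH17}.
\item[(K4)] $\bP_{p_c}(\K(0)\not\subset B(0,s))\lesssim s^{-2}$ \cite{KN11}. The $\bP_{p_c}$-probability that $\K(0)$ contains a vertex at intrinsic distance at least $s$ from $0$ is $\lesssim s^{-1}$ \cite{KN09}.
\item[(K5)] There is $a>0$ such that $\tau_q(0,x)\lesssim\la x\ra^{2-d}\exp(-a(p_c-q)^{1/2}|x|)$ for $0<q\le p_c$ \cite{HMS23}. In particular,
\[
\sum_x\tau_q(0,x)\lesssim(p_c-q)^{-1},\qquad\sum_x\la x\ra^2\tau_q(0,x)\lesssim(p_c-q)^{-2}.
\]
\end{enumerate}

We also use the BK inequality \cite{Gri99} and the tree-graph inequalities \cite{AN84}. The latter say that $x,y,z$ lie in one cluster with probability at most $\sum_w\tau_p(x,w)\tau_p(y,w)\tau_p(z,w)$. They also bound the probability that four points lie in one cluster by the sum, over the three ways of splitting them into pairs $\{x,y\}$ and $\{x',y'\}$, of
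\[
\sum_{w,w'}\tau_p(x,w)\tau_p(y,w)\tau_p(w,w')\tau_p(w',x')\tau_p(w',y').
\]
Finally, for $0<b<d$, we have the elementary estimates
\begin{equation}\label{eq:conv}
\sum_w\la x-w\ra^{-a}\la w-y\ra^{-b}\lesssim
\begin{cases}
\la x-y\ra^{d-a-b},&\text{if }d-b<a<d,\\
\la x-y\ra^{-b},&\text{if }a>d,
\end{cases}
\qquad
\sum_{y\in B(x,s)}\la y-w\ra^{2-d}\lesssim s^2,
\end{equation}
the last one uniformly in $w$ and $s\ge1$.

\subsection{Restatement of the main results}

The results on the conductivity all follow from two propositions and a comparison lemma.

\begin{proposition}\label{prop:lower}
For all $p\in(p_c,1]$, we have $\sperc(p)\gtrsim(p-p_c)^3$.
\end{proposition}

\begin{proposition}\label{prop:upper}
Let $\mu$ be any law on $[0,\infty)$ with finite mean, and let $0\le\kappa_0<\kappa$. Set
\[
q=\bE\big[(1-\kappa/c_e)_+\big],\qquad p=\bP(c_e>\kappa_0),\qquad\zeta=p_c-q,\qquad\delta=p-q,
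\]
and suppose that $0<q<p_c\le p$. Then
\[
\sigma(\mu)\lesssim\delta^3\zeta^{-2}\,\bE\big[\min\{c_e,\kappa^2/c_e\};\,c_e>\kappa_0\big]+\kappa_0\,\zeta^{-3d-12}.
\]
\end{proposition}

The comparison lemma is a form of the usual harmonic mean bound.

\begin{lemma}\label{lem:compare}
Let $(c_e,\eta_e)$ be i.i.d.\ pairs, with $c_e$ of law $\mu$ and $\eta_e$ Bernoulli with parameter $p'$. If $\bE[1/c_e\mid\eta_e=1]\le\bar r$, then $\sigma(\mu)\ge\sperc(p')/\bar r$. In particular, $\sperc$ is non-decreasing.
\end{lemma}

\begin{proof}
Given $\psi$, let $\bar\psi(\eta)=\bE[\psi(c)\mid\eta]$, so that $\bE[f_\psi(x)\mid\eta]=f_{\bar\psi}(x)$. Write $\nabla_ef$ for the increment of $f$ across $e$. On $\{\eta_e=1\}$, the Cauchy--Schwarz inequality gives
\[
(\nabla_ef_{\bar\psi})^2\le\bar r\,\bE[c_e(\nabla_ef_\psi)^2\mid\eta].
\]
Take expectations and use \eqref{eq:sigma}.
\end{proof}

\section{Coupling and construction of the environment}\label{sec:coupling}

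In Sections~\ref{sec:coupling}--\ref{sec:lower}, $M$ is a large number and $L$ is an integer which is large depending on $M$. We set
\begin{equation}\label{eq:param}
\eps=ML^{-2},\qquad m=\lceil M^{-3/2}L^{d-4}\rceil,\qquad N=M^{-3/2}L^{d-6},
\end{equation}
and assume that $\eps\le M^{-1/2}$ and $N\ge1$. Implicit constants do not depend on $M$ or $L$ until $M$ is fixed in Section~\ref{sec:lower}.

\subsection{Hubs}

For a finite set $A\subset\Z^d$, define
\[
I(A):=\sum_{v,v'\in A}\la v-v'\ra^{4-d},\qquad g_A(w):=\sum_{v\in A}\la v-w\ra^{2-d}.
\]
Note that $|A|\le I(A)$, and that $\sum_wg_A(w)^2\lesssim I(A)$ by \eqref{eq:conv}.

\begin{lemma}\label{lem:hub}
There are integers $\Lambda,\Lambda'\ge1$, depending only on $d$, such that the following has $\bP_{p_c}$-probability $\gtrsim L^{-2}$. The cluster $A=\K(x)$ is contained in $B(x,\Lambda L)$, and
\begin{equation}\label{eq:hub}
|A|\ge L^4,\qquad I(A)\le\Lambda'L^4,\qquad\text{all vertices of $A$ are within intrinsic distance $\Lambda L^2$ of $x$.}
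\end{equation}
\end{lemma}

\begin{proof}
By (K3), $\bP_{p_c}(|A|\ge L^4)\ge aL^{-2}$ for some $a>0$. By (K4), we can choose $\Lambda$ so that the containment and the bound on intrinsic distances each fail with probability at most $aL^{-2}/4$. The tree-graph inequality and \eqref{eq:conv} give
\begin{align*}
\bE_{p_c}\big[I(A\cap B(x,\Lambda L))\big]&\le\sum_{v\in B(x,\Lambda L)}\sum_{w,v'}\tau(x,w)\tau(w,v)\tau(w,v')\la v-v'\ra^{4-d}\\
&\lesssim\sum_{v\in B(x,\Lambda L)}\sum_w\la x-w\ra^{2-d}\la w-v\ra^{8-2d}\lesssim\Lambda^2L^2,
\end{align*}
since $2d-8>d$. By Markov's inequality, if $\Lambda'$ is large then $I(A\cap B(x,\Lambda L))$ exceeds $\Lambda'L^4$ with probability at most $aL^{-2}/4$.
\end{proof}

Fix $n\ge1$. We call the elements $i$ of $\{0,\dots,n\}^2$ \textbf{sites}, and say that $i$ is even or odd according to the parity of $i_1+i_2$. Set
\[
z_i=10\Lambda L\,(i_1,i_2,0,\dots,0),\qquad Q_i=B(z_i,2\Lambda L),\qquad R_i=B(z_i,30\Lambda L).
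\]
By a \textbf{copy} we mean a pair $(\omega,\xi)$ of independent bond percolations on $\Z^d$, with parameters $p_c$ and $\eps$. All copies used below are independent.

To each site $i$ we attach $m$ \textbf{seed clusters}. Each has its own copy and its own root, chosen independently and uniformly in $B(z_i,L)$, and it is the $\omega$-cluster of the root inside $Q_i$. Different seed clusters may overlap. A seed cluster is a \textbf{hub} if it satisfies \eqref{eq:hub}, with $x$ its root. By Lemma~\ref{lem:hub} and (K3), the number of hubs at a site is binomial with mean $\asymp N$. By (K1) and \eqref{eq:conv}, for every vertex $w$,
\begin{equation}\label{eq:dens1}
\bE\big[\text{number of seed clusters containing }w\big]\lesssim mL^{2-d}\lesssim M^{-3/2}L^{-2}.
\end{equation}

\subsection{Probes and links}

Let $A$ be a hub at an even site $i$, and let $\partial A$ be the set of edges $e=\{v,u\}$ with $v\in A$ and $u\notin A$. If $\xi(e)=1$ in the copy of $A$, then $A$ launches a \textbf{probe} through $e$. This is the $\omega$-cluster $W$ of $u$ inside $R_i\setminus A$, in a new copy. Hubs at odd sites launch nothing. Seed clusters and probes are together called \textbf{objects}.

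Given $A$, a vertex $w$ belongs to a probe of $A$ with probability $\lesssim\eps g_A(w)$. Together with \eqref{eq:dens1} and \eqref{eq:conv}, this yields
\begin{equation}\label{eq:dens2}
\bE\big[\text{number of objects containing }w\big]\lesssim M^{-3/2}L^{-2}(1+\eps L^2)\lesssim M^{-1/2}L^{-2}.
\end{equation}

Let $A'$ be a hub at a site $j$ adjacent to $i$. The probe $W$ \textbf{reaches} $A'$ if it contains a path from $u$ to $A'$ which is $\omega$-open in the copy of $W$ and has at most $\Lambda''L^2$ edges. The constant $\Lambda''$ will be chosen in Lemma~\ref{lem:hit}. In that case we select, by a fixed rule, a shortest such path $\gamma$. It meets $A'$ only at its last vertex. If the last edge of $\gamma$ has $\xi=1$ in the copy of $W$, we call $(A,W,A')$ a \textbf{link} from $i$ to $j$.

The path $\Gamma$ of the link follows an intrinsic geodesic of $A$ from its root to $v$, then $e$, then $\gamma$, and then an intrinsic geodesic of $A'$ to its root. It is self-avoiding, lies in $R_i$, and has $\lesssim L^2$ edges. We say that the link is \textbf{spoiled} if at least one of the following occurs:
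\begin{enumerate}
\item[(S1)] $\Gamma$ meets a seed cluster other than $A$ and $A'$, or a probe launched by a hub other than $A$;
\item[(S2)] $\Gamma$ meets a probe of $A$ other than $W$;
\item[(S3)] $W$ also forms a link with another hub at $j$.
\end{enumerate}

\subsection{The coupling}

We now place all the objects in one configuration.

\begin{lemma}\label{lem:coupling}
One can define, jointly with the objects, a Bernoulli percolation $\eta$ on $\Z^d$ with parameter $p_c+(1-p_c)\eps$, in which the path of every unspoiled link is open.
\end{lemma}

\begin{proof}
We sample the roots, and then inspect the variables of the copies one at a time, in three stages. First, we explore each seed cluster, inspecting $\omega$ in its copy on all edges with an endpoint in the cluster. Second, we inspect $\xi$ on $\partial A$ in the copy of each hub $A$ at an even site. Third, we explore each probe in the same way as the seed clusters, and inspect $\xi$ in its copy on the last edges of its paths $\gamma$. At every step, the next variable to be inspected is determined by the roots and the previous answers.

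Let $\omega^*(e)$ be the answer obtained on the first occasion that an $\omega$-variable at $e$ is inspected, in whichever copy, and define $\xi^*(e)$ likewise. Each of these answers is a Bernoulli variable with the correct parameter, independent of the past. After filling in the undefined values independently, $(\omega^*,\xi^*)$ therefore has the law of a copy. Set $\eta=\max\{\omega^*,\xi^*\}$.

An object only inspects edges having an endpoint in it. Hence, if $(A,W,A')$ is unspoiled, the edges of $\Gamma$ are inspected by no objects other than $A$, $W$ and $A'$. The edges of the two geodesics receive $\omega^*=1$ from their hubs, which are far apart and are explored before $W$. The edges of $\gamma$ other than the last have no endpoint in $A\cup A'$, so they receive $\omega^*=1$ from $W$. The edge $e$ receives $\xi^*=1$ from $A$. The last edge of $\gamma$ has no endpoint in $A$, and $A'$ inspects no $\xi$-variable, so this edge receives $\xi^*=1$ from $W$.
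\end{proof}

\section{Estimates on links}\label{sec:links}

Throughout this section, $i$ is an even site and $j$ is adjacent to $i$.

\subsection{Links between two given hubs}

Fix possible values $A$ and $A'$ of hubs at $i$ and $j$. For $e\in\partial A$, let $\pi(e)$ be the probability that a probe launched through $e$ reaches $A'$. The expected number of links from $A$ to $A'$ is then $\eps^2\sum_{e\in\partial A}\pi(e)$.

We begin with some deterministic bounds. The boxes $U=B(z_i,3\Lambda L)$ and $U'=B(z_j,3\Lambda L)$ are at distance $\asymp L$ from each other. By \eqref{eq:hub},
\begin{equation}\label{eq:g}
\sum_wg_A(w)^2\lesssim L^4,\qquad g_A(w)\lesssim L^4|w-z_i|^{2-d}\lesssim L^{6-d}\quad\text{for }w\notin U,
\end{equation}
and the same holds for $A'$ and $U'$. Splitting the sum according to whether $w\in U'$, we get
\begin{equation}\label{eq:ggg}
\sum_wg_A(w)^2g_{A'}(w)\lesssim L^{6-d}L^4+L^{12-2d}\sum_{w\in U'}g_{A'}(w)\lesssim L^{10-d}+L^{18-2d}\lesssim L^{10-d}.
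\end{equation}

The next lemma is a second moment estimate for a hitting probability, in which $|A|^2/I(A)$ plays the role of a capacity. Capacities of this kind for critical percolation are studied in \cite{ASS25}.

\begin{lemma}\label{lem:hit}
The constant $\Lambda''$ can be chosen, depending only on $d$, so that $\sum_{e\in\partial A}\pi(e)\asymp L^{10-d}$ for all such $A$ and $A'$.
\end{lemma}

\begin{proof}
The upper bound holds because $|\partial A|\lesssim L^4$ and $\pi(e)\lesssim|A'|L^{2-d}\lesssim L^{6-d}$.

For the lower bound, consider a single critical percolation. Let $Z$ be the number of pairs $(v,v')\in A\times A'$ joined by an open path in $R_i$ with at most $\Lambda''L^2$ edges. The part of such a path after its last visit to $A$ starts at the outer endpoint of an edge of $\partial A$ and avoids $A$. Hence
\begin{equation}\label{eq:lastexit}
\sum_{e\in\partial A}\pi(e)\ge\bP_{p_c}(Z>0)\ge\frac{\bE_{p_c}[Z]^2}{\bE_{p_c}[Z^2]}.
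\end{equation}

By (K2), $v\leftrightarrow v'$ inside $R_i$ with probability $\gtrsim L^{2-d}$. By the BK inequality, the expected number of vertices lying on some open self-avoiding path from $v$ to $v'$ is at most $\sum_w\tau(v,w)\tau(w,v')\lesssim L^{4-d}$. So there is such a path with more than $\Lambda''L^2$ edges with probability $\lesssim L^{2-d}/\Lambda''$. Choosing $\Lambda''$ large, we obtain
\[
\bE_{p_c}[Z]\gtrsim|A||A'|L^{2-d}\ge L^{10-d}.
\]

If $v_1\leftrightarrow v_1'$ and $v_2\leftrightarrow v_2'$, then either these events occur disjointly or all four points lie in one cluster. The BK and tree-graph inequalities thus give $\bE_{p_c}[Z^2]\lesssim L^{20-2d}+T_1+T_2$, where
\[
T_1=\sum_{w,w'}g_A(w)^2\,\tau(w,w')\,g_{A'}(w')^2,\qquad
T_2=\sum_{w,w'}g_A(w)g_{A'}(w)\,\tau(w,w')\,g_A(w')g_{A'}(w').
\]
By \eqref{eq:g}, the terms of $T_1$ with $w\in U$ and $w'\in U'$ contribute $\lesssim L^4L^{2-d}L^4$. Moreover, uniformly in $w'$,
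\[
\sum_{w\notin U}g_A(w)^2\tau(w,w')\lesssim L^8\sum_{w\notin U}|w-z_i|^{4-2d}\la w-w'\ra^{2-d}\lesssim L^{14-2d}.
\]
So the terms with $w\notin U$ contribute $\lesssim L^{18-2d}$, and by symmetry so do those with $w'\notin U'$.

Every $w$ lies outside $U$ or outside $U'$, so $g_Ag_{A'}\lesssim L^{6-d}g_{A\cup A'}$. By \eqref{eq:conv}, and since $A\cup A'$ has diameter $\lesssim L$,
\[
T_2\lesssim L^{12-2d}\sum_{v,v'\in A\cup A'}\la v-v'\ra^{6-d}\lesssim L^{14-2d}\,I(A\cup A')\lesssim L^{14-2d}(L^4+L^{12-d})\lesssim L^{18-2d}.
\]
As $d\ge10$, we conclude that $\bE_{p_c}[Z^2]\lesssim L^{10-d}$. Insert the two moment bounds in \eqref{eq:lastexit}.
\end{proof}

We record that, by \eqref{eq:param},
\begin{equation}\label{eq:count}
N^2\eps^2L^{10-d}=M^{1/2}N.
\end{equation}
Thus a typical hub has about $M^{1/2}$ links.

\subsection{Spoiled links}

We next show that only a proportion $\lesssim M^{-1/2}$ of the links is spoiled. Let $Y$ be the number of spoiled links from $i$ to $j$.

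\begin{lemma}\label{lem:spoiled}
We have $\bE[Y]\lesssim N$.
\end{lemma}

\begin{proof}
Fix one of the $m$ seed clusters at $i$ and one of those at $j$, and condition on them being hubs $A$ and $A'$. The expected number of pairs of hubs is $\lesssim N^2$. By \eqref{eq:count}, it is therefore enough to show that the conditional expected number of spoiled links from $A$ to $A'$ is $\lesssim M^{-1/2}\eps^2L^{10-d}$.

\emph{Case (S1).} The other seed clusters and their probes are independent of $A$, $A'$ and the probes of $A$. By \eqref{eq:dens2}, they meet a given path with $\lesssim L^2$ edges with probability $\lesssim M^{-1/2}$. Lemma~\ref{lem:hit} now gives the required bound.

\emph{Case (S2).} Probes of $A$ avoid $A$. Given the link, the other probes of $A$ meet $\Gamma$ with probability $\lesssim\eps\sum_{w\in\Gamma\setminus A}g_A(w)$. The vertices of $\Gamma$ in $A'$ contribute $\lesssim L^2L^{6-d}\le1$ to this sum, by \eqref{eq:g}. The remaining ones lie on $\gamma$. By the BK inequality, a probe started at $u$ reaches $A'$ with $w\in\gamma$ with probability $\lesssim\tau(u,w)g_{A'}(w)$. Summing over $e\in\partial A$ and using \eqref{eq:ggg}, the expected number of links satisfying (S2) is
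\[
\lesssim\eps^3\Big(L^{10-d}+\sum_wg_A(w)^2g_{A'}(w)\Big)\lesssim\eps\cdot\eps^2L^{10-d}.
\]
This suffices, since $\eps\le M^{-1/2}$.

\emph{Case (S3).} Suppose that $W$ also forms a link with a hub $A''$. If the two paths $\gamma$ have the same last edge, then $A''$ meets $\Gamma$, and we are in case (S1). Otherwise, $A''$ meets $W$ and a second $\xi$-variable in the copy of $W$ equals one. Given $A$, $A'$, $W$ and the first link, \eqref{eq:dens1} shows that this happens for some $A''$ with probability
\[
\lesssim\eps|W|M^{-3/2}L^{-2}=M^{-1/2}L^{-4}|W|.
\]
By the tree-graph inequality and \eqref{eq:conv}, a probe started at $u$ satisfies
\[
\bE\big[|W|;\,W\text{ reaches }A'\big]\le\sum_{y\in R_i}\sum_{v'\in A'}\sum_w\tau(u,w)\tau(w,y)\tau(w,v')\lesssim L^2\sum_{v'\in A'}\la u-v'\ra^{4-d}\lesssim L^{10-d}.
\]
Summing over the $\lesssim L^4$ edges of $\partial A$, we obtain the bound $\eps^2L^4\cdot M^{-1/2}L^{-4}\cdot L^{10-d}$, as required.
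\end{proof}

\subsection{Good edges}

Choose $a_1,a_2>0$, depending only on $d$, so that the mean number of hubs at a site lies between $2a_1N$ and $a_2N/2$. Call a set of hubs at a site \textbf{large} if it contains at least a quarter of the hubs at that site. We say that the edge $\{i,j\}$ between sites is \textbf{good} if both sites have at least $a_1N$ hubs, and for all large sets $S$ at $i$ and $S'$ at $j$ there is an unspoiled link from a hub in $S$ to a hub in $S'$.

\begin{proposition}\label{prop:good}
If $M$ is large enough, and $L$ is large enough depending on $M$, then $\{i,j\}$ fails to be good with probability $\lesssim M^{-1/4}$, uniformly in $n$, $i$ and $j$.
\end{proposition}

\begin{proof}
Let $\mathcal{F}$ be generated by the roots and the $\omega$-configurations of all seed clusters. Let $\mathcal{A}\in\mathcal{F}$ be the event that the numbers of hubs at $i$ and $j$ lie in $[a_1N,a_2N]$ and that $\bE[Y\mid\mathcal{F}]\le M^{1/4}N$. By binomial concentration, Lemma~\ref{lem:spoiled} and Markov's inequality, for $L$ large we have
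\begin{equation}\label{eq:markov}
\bP(\mathcal{A}^c)+\bP(Y>M^{1/4}N)\lesssim M^{-1/4}.
\end{equation}

Condition on $\mathcal{F}$, and suppose that $\mathcal{A}$ holds. For large sets $S$ and $S'$, let $V(S,S')$ be the number of pairs $(A,e)$, with $A\in S$ and $e\in\partial A$, such that a probe is launched through $e$ and forms a link with at least one hub in $S'$. Different pairs use different variables, so $V(S,S')$ is a sum of conditionally independent indicators.

By (S3), $V(S,S')$ is at least the number of links from $S$ to $S'$ minus $Y$. Lemma~\ref{lem:hit} and \eqref{eq:count} then give a constant $a_3>0$, depending only on $d$, such that for $M$ large
\[
\bE[V(S,S')\mid\mathcal{F}]\ge2a_3M^{1/2}N-M^{1/4}N\ge a_3M^{1/2}N\ge2M^{1/4}N.
\]
By Chernoff's bound,
\[
\bP\big(V(S,S')\le M^{1/4}N\mid\mathcal{F}\big)\le\exp(-a_3M^{1/2}N/8).
\]
There are at most $4^{a_2N}$ pairs $(S,S')$. So, if $M$ is large, then with conditional probability at least $1-e^{-N}$ every pair of large sets is joined by more than $M^{1/4}N$ links. When also $Y\le M^{1/4}N$, one of these links is unspoiled. Since $N\to\infty$ as $L\to\infty$, the result follows from \eqref{eq:markov}.
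\end{proof}

\section{Proof of the lower bound}\label{sec:lower}

All the objects attached to a site $i$ lie in $R_i$. Hence the goodness of an edge depends only on the roots and copies attached to sites within a bounded distance of it, and this distance does not depend on $M$ or $L$. By Proposition~\ref{prop:good} and the domination theorem of Liggett, Schonmann and Stacey \cite{LSS97}, we can fix $M$ and $L_0$, depending only on $d$, so that for all $L\ge L_0$ and all $n$ the good edges dominate Bernoulli bond percolation with parameter $3/4$ on $\{0,\dots,n\}^2$. From now on, implicit constants may depend on this $M$. In particular, $N\asymp L^{d-6}$.

Let $\eta$ be as in Lemma~\ref{lem:coupling}. For $f:\Z^d\to\R$ and $R\subset\Z^d$, let $\mathcal{E}_R(f)$ be the sum of $(\nabla_ef)^2$ over the $\eta$-open edges with both endpoints in $R$. If there are hubs at the site $i$, list the values of $f$ at their roots, with multiplicity, and let $m_i(f)$ be a median which belongs to this list.

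\begin{lemma}\label{lem:median}
If $\{i,j\}$ is good and $i$ is even, then every $f:\Z^d\to\R$ satisfies
\[
\mathcal{E}_{R_i}(f)\gtrsim L^{d-8}\big(m_i(f)-m_j(f)\big)^2.
\]
\end{lemma}

\begin{proof}
Suppose that $m_i(f)\le m_j(f)$; the other case is treated by reversing the inequalities. Let $S$ be the set of hubs at $i$ with $f\le m_i(f)$ at the root, and $S'$ the set of hubs at $j$ with $f\ge m_j(f)$ at the root. Each contains at least half of the hubs at its site.

Choose an unspoiled link from $S$ to $S'$, remove its two hubs from $S$ and $S'$, and repeat. The sets remain large until at least $a_1N/4$ links have been chosen. These links have no object in common. Each of their paths lies in the union of its own three objects and meets no other object, so the paths are vertex-disjoint. They are $\eta$-open by Lemma~\ref{lem:coupling}, and each has $\lesssim L^2$ edges. By the Cauchy--Schwarz inequality, each contributes $\gtrsim L^{-2}(m_i(f)-m_j(f))^2$ to $\mathcal{E}_{R_i}(f)$.
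\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Fix $L\ge L_0$ and a bounded measurable $\psi$, and let $f(x)=x_1+\psi(\theta_x\eta)$. Denote by $\sigma_\psi$ the expectation in \eqref{eq:sigma}, with $\eta$ in place of $c$. The set $R=\bigcup_iR_i$ has $\lesssim n^2L^d$ vertices, so by stationarity
\begin{equation}\label{eq:stationary}
\bE[\mathcal{E}_R(f)]\lesssim n^2L^d\sigma_\psi.
\end{equation}

In supercritical bond percolation on $\Z^2$, the square of side $n$ has $\gtrsim n$ edge-disjoint open left-right crossings with probability tending to one \cite[Lemma 11.22]{Gri99}. So, for $n$ large, the good edges contain $\gtrsim n$ such crossings with probability at least $1/2$. We have $|m_i(f)-10\Lambda Li_1|\le L+\|\psi\|_\infty$. Hence, for $n$ large, $m_i(f)$ increases by at least $nL$ from one end of a crossing to the other. On the above event, it follows that
\[
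n^2L\lesssim\sum_{\{i,j\}\text{ good}}|m_i(f)-m_j(f)|\lesssim n\bigg(\sum_{\{i,j\}\text{ good}}\big(m_i(f)-m_j(f)\big)^2\bigg)^{1/2}.
\]
The boxes $R_i$ have bounded overlap, so Lemma~\ref{lem:median} gives $\mathcal{E}_R(f)\gtrsim n^2L^{d-6}$ on this event. Comparing with \eqref{eq:stationary}, we find $\sigma_\psi\gtrsim L^{-6}$, with a constant that does not depend on $\psi$. Thus
\[
\sperc\big(p_c+(1-p_c)ML^{-2}\big)\gtrsim L^{-6}\qquad\text{for all integers }L\ge L_0.
\]
Since $\sperc$ is non-decreasing, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
The construction takes place in the slab $\Sigma=\Z^2\times[-30\Lambda L,30\Lambda L]^{d-2}$. Let $f$ be constant on the $\eta$-clusters of $\Sigma$, with different values on different clusters. By Lemma~\ref{lem:median}, $m_i(f)=m_j(f)$ whenever $\{i,j\}$ is good. Since medians are attained at roots, a good path from $i$ to $j$ implies that a single cluster of $\Sigma$ meets both $B(z_i,L)$ and $B(z_j,L)$.

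The central site is joined to the boundary of $\{0,\dots,n\}^2$ by a good path with probability bounded below uniformly in $n$. By translation invariance, and letting $n\to\infty$, there is an infinite cluster in $\Sigma$ with positive probability. Therefore $p_c(S_{60\Lambda L})\le p_c+ML^{-2}$ for $L\ge L_0$. As $p_c(S_k)$ is non-increasing in $k$, this proves the upper bound.

The lower bound is standard. By (K1), $\chi:=\sup_x\sum_{y\in S_k}\tau(x,y)\lesssim k^2$. Realise percolation with parameter $p_c+s$ as the union of a critical configuration and an independent one with parameter $s/(1-p_c)$. Cut a self-avoiding open path in $S_k$ at the edges which are not open in the first configuration. By the BK inequality, the expected size of a cluster of $S_k$ is at most $\sum_{\ell\ge0}\chi\,(2d\chi s/(1-p_c))^\ell$. This is finite when $s$ is a small enough multiple of $k^{-2}$.
\end{proof}

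\section{Proof of the upper bound}\label{sec:upper}

We first need a bound on the probability of reaching a sparse set of marked vertices. Its proof is the relative entropy argument of Dewan and Muirhead \cite{DM23} and Hutchcroft \cite{Hut22}, which we include for completeness.

\begin{lemma}\label{lem:pin}
Let $\delta\in(0,1]$ and $p\le p_c+\delta$. Mark the vertices independently with probability $\delta^3$. Then the $\bP_p$-cluster of the origin contains a marked vertex with probability $\lesssim\delta$. In particular, it is infinite with probability $\lesssim\delta$.
\end{lemma}

\begin{proof}
We may assume that $\delta\le(1-p_c)/2$ and $p=p_c+\delta$. Let $s=\lceil\delta^{-2}\rceil$, and explore $\K(0)$ edge by edge until it is exhausted or $s$ vertices have been found. By (K3), the expected number of edges inspected under $\bP_{p_c}$ is $\lesssim s^{1/2}$. Each inspection contributes $\lesssim\delta^2$ to the relative entropy of the law of the exploration under $\bP_{p_c}$ with respect to its law under $\bP_p$. By the chain rule, this relative entropy is $\lesssim\delta$. It dominates the squared Hellinger distance, so
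\[
\Big(\bP_p(|\K(0)|\ge s)^{1/2}-\bP_{p_c}(|\K(0)|\ge s)^{1/2}\Big)^2\lesssim\delta.
\]
Hence $\bP_p(|\K(0)|\ge s)\lesssim\delta$, by (K3). A cluster with fewer than $s$ vertices contains a mark with probability at most $s\delta^3\lesssim\delta$.
\end{proof}

For the rest of the section we are in the setting of Proposition~\ref{prop:upper}. Note that $\zeta\le\delta$.

\subsection{The test function}

Given the conductances, we independently give each edge one of three states. An edge with $c_e\le\kappa_0$ is \textbf{absent}. An edge with $c_e>\kappa_0$ is \textbf{present}; it is a \textbf{wall} with probability $\min\{1,\kappa/c_e\}$, and \textbf{short} otherwise. After averaging over the conductances, the states are i.i.d., and an edge is short with probability $q$ and a wall with probability $\delta$. We also mark the vertices independently with probability $h=\delta^3$.

In this section, $\K(x)$ denotes the cluster of $x$ for the short edges. It is finite, since $q<p_c$. Let $H$ be the graph whose vertices are these clusters, two of them being adjacent if a wall joins them. A cluster is marked if it contains a marked vertex.

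Suppose that the component of a cluster $K$ in $H$ contains a marked cluster. We say that $K'$ \textbf{separates} $K$ if every path in $H$ from $K$ to a marked cluster contains $K'$. Thus $K$ separates itself, and we call $K$ a \textbf{core} cluster if no other cluster separates it.

\begin{lemma}\label{lem:core}
Each such $K$ is separated by exactly one core cluster $K^*$. If $K_1$ and $K_2$ are adjacent in $H$ and $K_1^*\ne K_2^*$, then there are two vertex-disjoint paths in $H$, from $K_1$ and from $K_2$, to marked clusters. In that case $K_1^*=K_1$ and $K_2^*=K_2$.
\end{lemma}

\begin{proof}
Fix a self-avoiding path from $K$ to a marked cluster. It contains every cluster that separates $K$; let $K^*$ be the last of them. Any cluster separating $K^*$ lies on the remainder of the path and also separates $K$, so $K^*$ is a core cluster. If $K'$ were an earlier core cluster on the path, we could follow the path to $K'$ and then continue to a marked cluster while avoiding $K^*$, which is impossible. This proves the first claim.

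Suppose that $K_1$ is not a core cluster. Then the component of $K_1$ in $H\setminus\{K_1^*\}$ contains no marked cluster. Its neighbour $K_2$ either equals $K_1^*$ or lies in this component. In both cases $K_1^*$ separates $K_2$, so $K_2^*=K_1^*$. Hence, if $K_1^*\ne K_2^*$, then $K_1$ and $K_2$ are distinct core clusters. No single cluster then separates both, and Menger's theorem provides the two paths.
\end{proof}

For a finite set $K$, let $b(K)$ be the first coordinate of its barycentre. Define
\[
f(x):=b(\K(x)^*)
\]
when the component of $\K(x)$ in $H$ contains a marked cluster. Otherwise that component is almost surely finite, and we let $f(x)$ be the first coordinate of the barycentre of its union. The field $f(x)-x_1$ is a shift-covariant function of the states and marks, and $\nabla_ef=0$ when $e$ is short.

\subsection{Energy estimates}

We need a crude bound for all edges, and a sharp one for walls.

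\begin{lemma}\label{lem:crude}
We have $\bE[f(0)^2]\lesssim\zeta^{-3d-12}$.
\end{lemma}

\begin{proof}
Suppose that $\K(0)^*$ exists. Let $G$ be the cluster of $0$ for the present edges after the vertices of $\K(0)^*$ have been deleted, with $G=\emptyset$ if $\K(0)$ is a core cluster. Then $G$ contains no marked vertex. Moreover, $\K(0)^*=\K(z)$ for some $z$ with $|z|\le|G|$, and so $|f(0)|\le|G|+|\K(z)|$.

For fixed $z$, the set $\K(z)$ and the present cluster of $0$ in its complement are independent of the marks. If the latter has $\ell$ vertices, it is unmarked with probability $(1-h)^\ell$. When $\K(0)^*$ does not exist, the whole present cluster of $0$ is unmarked and its size bounds $|f(0)|$. Therefore
\[
\bE[f(0)^2]\lesssim\sum_{\ell\ge0}(\ell+1)^d\big(\ell^2+\bE[|\K(0)|^2]\big)(1-h)^\ell\lesssim h^{-d-3}\zeta^{-3},
\]
because $\bE[|\K(0)|^2]\le\bE[|\K(0)|]^3\lesssim\zeta^{-3}$ by the tree-graph inequality and (K5). Finally, $h\ge\zeta^3$.
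\end{proof}

\begin{lemma}\label{lem:wall}
For every edge $e$, we have $\bE[(\nabla_ef)^2\mid e\text{ is a wall}]\lesssim\delta^3\zeta^{-2}$.
\end{lemma}

\begin{proof}
Let $e=\{x,y\}$, and condition throughout on $e$ being a wall. Let $\mathcal{B}$ be the event that $\nabla_ef\ne0$. On $\mathcal{B}$, Lemma~\ref{lem:core} shows that $\K(x)$ and $\K(y)$ are distinct core clusters, so
\begin{equation}\label{eq:grad}
|\nabla_ef|\le1+|b(\K(x))-x_1|+|b(\K(y))-y_1|.
\end{equation}

Condition further on $\K(x)=K$, with $y\notin K$. The marks, and the states of the edges with no endpoint in $K$, keep their original law. The edges of $\partial K$ other than $e$ are independently walls with probability $\delta/(1-q)\lesssim\delta$. On $\mathcal{B}$, the two paths of Lemma~\ref{lem:core} show that $y$ is joined to a marked vertex by present edges off $K$, and that one of the following also holds:
\begin{itemize}
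\item $K$ contains a marked vertex;
\item some edge of $\partial K$ other than $e$ is a wall, and its outer endpoint is joined off $K$ to a marked vertex by present edges, disjointly from the connection of $y$.
\end{itemize}
The present edges have density $p\le p_c+\delta$. Applying the BK inequality to the edges and marks, and then Lemma~\ref{lem:pin}, we get
\[
\bP(\mathcal{B}\mid\K(x)=K,\ e\text{ is a wall})\lesssim|K|h\delta+|K|\delta\cdot\delta^2\lesssim|K|\delta^3.
\]

By Jensen's inequality, $|K|\,(1+|b(K)-x_1|^2)\le2\sum_{z\in K}\la z-x\ra^2$. Conditioning $e$ to be a wall only makes $\K(x)$ smaller, so (K5) yields
\[
\bE\big[1+|b(\K(x))-x_1|^2;\,\mathcal{B}\ \big|\ e\text{ is a wall}\big]\lesssim\delta^3\sum_z\la z-x\ra^2\tau_q(x,z)\lesssim\delta^3\zeta^{-2}.
\]
The same bound holds with $y$ in place of $x$, and \eqref{eq:grad} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
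Average over the states and marks, setting $F(x)=\bE[f(x)\mid c]$. By Lemma~\ref{lem:crude}, $F=f_\psi$ for a square-integrable function $\psi$ of the conductances. If $c_e>\kappa_0$, then $e$ is either short or a wall, so
\[
\nabla_eF=\min\{1,\kappa/c_e\}\ \bE[\nabla_ef\mid c,\ e\text{ is a wall}].
\]
Given that $e$ is a wall, $f$ is independent of $c_e$. Since $c_e\min\{1,\kappa/c_e\}^2=\min\{c_e,\kappa^2/c_e\}$, Jensen's inequality and Lemma~\ref{lem:wall} give
\[
\bE\big[c_e(\nabla_eF)^2;\,c_e>\kappa_0\big]\lesssim\delta^3\zeta^{-2}\,\bE\big[\min\{c_e,\kappa^2/c_e\};\,c_e>\kappa_0\big].
\]
For the remaining edges, Lemma~\ref{lem:crude} gives
\[
\bE\big[c_e(\nabla_eF)^2;\,c_e\le\kappa_0\big]\le\kappa_0\,\bE[(\nabla_ef)^2]\lesssim\kappa_0\,\zeta^{-3d-12}.
\]

It remains to replace $\psi$ by a bounded function. Let $\psi_s$ be its truncation to $[-s,s]$. Then $\nabla_ef_{\psi_s}\to\nabla_eF$ as $s\to\infty$, and $|\nabla_ef_{\psi_s}|\le2+|\nabla_eF|$. Since $\mu$ has finite mean, dominated convergence applies in \eqref{eq:sigma}.
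\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:walls}]
For the lower bound, let $\varrho=\varrho(2p/\eps)$. By \eqref{eq:rho},
\[
\nu(\varrho,\infty)\le\frac{\eps}{2p}\le\frac12,\qquad\int_{(0,\varrho]}r\,\nu(dr)\le\frac{\eps\varrho}{2p}.
\]
Hence the open edges of resistance at most $\varrho$ have density at least $p_c+\eps/2$, and mean resistance $\lesssim\eps\varrho$. Lemma~\ref{lem:compare} and Proposition~\ref{prop:lower} give $\sigma(\mu_{p,\nu})\gtrsim\eps^3/(\eps\varrho)$.

For the upper bound, apply Proposition~\ref{prop:upper} with $\kappa=1/\varrho(p/(2\eps))$ and $\kappa_0=0$. By \eqref{eq:rho}, we have $q=p-2\eps$, so that $\zeta=\eps$ and $\delta=2\eps$. Moreover,
\[
\bE\big[\min\{c_e,\kappa^2/c_e\};\,c_e>0\big]\le\kappa\,\bE\big[\min\{1,\kappa/c_e\};\,c_e>0\big]=\kappa\delta.
\]
It follows that $\sigma(\mu_{p,\nu})\lesssim\eps^2\kappa$.
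\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perc}]
The lower bound is Proposition~\ref{prop:lower}. For $p-p_c\le p_c/2$, the upper bound is Theorem~\ref{thm:walls} with $\nu$ the point mass at $1$, for which $\varrho(n)=n$. For larger $p$, it follows from $\sperc(p)\le1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:walk}]
Let $\vartheta=\bP(0\in\mathcal{C}_\infty)$ and $\bar c=\int r^{-1}\nu(dr)$. We have $\vartheta\lesssim\eps$ by Lemma~\ref{lem:pin}, and $\vartheta\gtrsim\eps$ by the mean-field bound of \cite{AB87}. On $\{0\in\mathcal{C}_\infty\}$, the origin has between $1$ and $2d$ open edges. Their conductances have mean $\bar c$ given the set of open edges. So the denominator in \eqref{eq:D} is $\asymp\bar c\,\eps$, which proves the first claim.

In the three cases, \eqref{eq:rho} and Karamata's theorem show that $\varrho(n)$ is regularly varying and of order $n$, $n\log n$ and $d_{n,0}$ respectively. Now apply Theorem~\ref{thm:walls}.
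\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Let $\kappa=e^{-\beta p_c}$. The edges with $U\le p_c+1/\beta$ have density $p_c+1/\beta$ and mean resistance $\lesssim1/(\kappa\beta)$. Lemma~\ref{lem:compare} and Proposition~\ref{prop:lower} give $\sigma(\mu_\beta)\gtrsim\kappa\beta^{-2}$.

For the upper bound, apply Proposition~\ref{prop:upper} with this $\kappa$ and with $\kappa_0=\kappa\beta^{-3d-15}$. For large $\beta$,
\[
\zeta=\int_0^{p_c}e^{-\beta(p_c-u)}\,du\asymp\frac1\beta,\qquad\delta\asymp\frac{\log\beta}{\beta},\qquad
\bE\big[\min\{c_e,\kappa^2/c_e\}\big]=\kappa\int_0^1e^{-\beta|u-p_c|}\,du\le\frac{2\kappa}{\beta}.
\]
Therefore $\sigma(\mu_\beta)\lesssim\kappa\beta^{-2}(\log\beta)^3+\kappa\beta^{-3}$, as required.
\end{proof}

\end{document}
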